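\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\newcommand{\V}{\mathsf V}
\newcommand{\Hh}{\mathsf H}

\begin{document}
\title{The KPZ fixed point at the edges of a thin rough region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Domino shuffling turns the two-periodic Aztec diamond into a growth process. For the weight $a=n^{-1+\gamma}$ with $0<\gamma<3/5$, we prove that the last path at the rough-smooth boundary converges, jointly in space and time, to the KPZ fixed point, and that the frozen boundary converges to an independent copy. An edge of the smooth phase with a general initial shape converges to the KPZ fixed point with the corresponding initial data. The proof uses no correlation kernel. It writes the shuffle as a two-player game and traps the boundary between two polynuclear growth processes.
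\end{abstract}
\maketitle

\section{Introduction}
The two-periodic Aztec diamond is a dimer model in which frozen, rough and smooth regions coexist \cite{CY,CJ,DK}. Its rough-smooth boundary is the edge of a facet that has fluctuations of its own, and a recurring question has been whether such an edge belongs to the KPZ universality class. For a diamond of one given size much is now known. Beffara, Chhita and Johansson found the Airy point process in an averaged height function \cite{BCJ1}, and proposed a level line, the \emph{last path}, as the microscopic boundary \cite{BCJ2}. Johansson and Mason \cite{JM} proved that the finite dimensional distributions of this path converge to those of the Airy process when the weight is $a=n^{-1+\gamma}$ with $\gamma<1/3$, so that the rough region is thin. For fixed $a$, Chhita, Dauvergne and Finn \cite{CDF} proved that the Temperleyan backbone paths converge to the Airy line ensemble.

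The Airy process is only one time slice, for one initial condition, of the universal limit of the KPZ class. That limit is the KPZ fixed point \cite{MQR,DOV}. The Aztec diamond has a natural time variable, because domino shuffling \cite{EKLP,Pr} grows each diamond from the previous one. At the frozen boundary of the uniform model the shuffle is an exclusion process \cite{JPS,J05}, so the space-time limit follows from results on last passage percolation. No such reduction is available at the rough-smooth boundary. The last path interacts with the other paths and with the smooth phase, and the determinantal formulas for dynamics of this type cover only space-like separated points \cite{BF}. The two-periodic shuffle has been studied in the bulk of the rough and smooth phases \cite{CT1,CT2}, but to our knowledge no multi-time limit was known at a rough-smooth boundary.

We obtain the full space-time limit for $a=n^{-1+\gamma}$ and every $\gamma\in(0,3/5)$. The last path converges, uniformly on compact sets, to the KPZ fixed point started from a narrow wedge. The frozen boundary on the other side of the rough region converges to an independent copy. We also start the shuffle from an edge of general shape, with an arbitrary configuration behind it, and obtain the KPZ fixed point with general initial data. A single time slice of the first result gives the theorem of \cite{JM}, in a larger range of $\gamma$ and in a stronger topology. We do not reach fixed $a$, for which the multi-time limit remains open.

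The proof starts by writing the shuffle as a min-max recursion for the height function. The height is then the value of a random-turn game, in the spirit of \cite{PSSW}, in which one player moves vertically and the other horizontally. For small $a$ half of the coins that decide the turns are strongly biased, and we call their rare outcomes defects. Either player can walk around sparse defects; this is the stability mechanism of Toom's eroders \cite{To}. One pattern of three coins forces the vertical player to give way, and these patterns turn out to be the nucleations of a polynuclear growth (PNG) process. A strategy for each player then bounds the boundary from one side by PNG. The passage to Poisson points uses a form of the dilation argument of Basdevant and Gerin \cite{BG}. The only integrable inputs are the validity of the shuffle and known results on longest increasing subsequences \cite{DV,Se}.

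Section \ref{sec:def} contains the definitions and main theorems, and reduces the limit theorems to a comparison with PNG, Theorem \ref{thm:comp}. In Section \ref{sec:local} we derive the recursion and the local inequalities that follow from it. Section \ref{sec:avoid} shows how defects are avoided. The upper and lower bounds in the comparison are proved in Sections \ref{sec:upper} and \ref{sec:lower}. Section \ref{sec:misc} collects three lemmas on last passage percolation.

\section{Definitions and results}\label{sec:def}

\subsection{Definition of the model}
The Aztec diamond graph of order $k$ has vertex set $\{(x,y)\in(\Z+\frac12)^2:|x|+|y|\le k\}$ and nearest neighbour edges. We label each face of the lattice by its centre $(i,j)\in\Z^2$, and north is the direction of increasing $j$. Congruences are modulo $2$ unless stated otherwise.

At order $k=2s$, the faces with $i\equiv s$, $j\equiv s+1$ are the \emph{$a$-faces} and those with $i\equiv s+1$, $j\equiv s$ are the \emph{$b$-faces}. Each edge borders exactly one of these, and it has weight $a$ or $1$ accordingly. The \emph{two-periodic Aztec diamond} is the random perfect matching chosen with probability proportional to the product of its weights.

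The height function $h$ of a matching of order $k$ equals $|i|-|j|$ when $|i|+|j|\in\{k,k+1\}$. If $i+j\equiv k+1$, then $h(i,j)$ minus the height of an adjacent face is $1$ for a horizontal neighbour and $-1$ for a vertical neighbour. When a dimer separates the two faces, these differences are instead $-3$ and $3$. On $a$-faces $h\equiv-1\pmod 4$. For $k=n\in4\mathbb N$, the map $(i,j)\mapsto(n-i-j,n+i-j)$ gives the coordinates of \cite{JM}, and the height function used there is $h+n+1$.

Throughout, $n$ is a large parameter, $\gamma\in(0,2/3)$ is fixed, and
\[
a=n^{-1+\gamma},\qquad p_n=(an)^{1/3},\qquad q_n=(n^2/a)^{1/3}.
\]
The same $a$ is used at all orders. An event holds \emph{with high probability} if its probability tends to one as $n\to\infty$. Constants $C,c$ do not depend on $n$.

\subsection{Domino shuffling}
A \emph{site} is a point $(i,j,t)\in\Z^3$ with $i+j+t$ even. Each site carries an independent coin with values $\V$ and $\Hh$. For $t$ odd the coin is fair. For $t=2s$ the site is \emph{high} if $i\equiv j\equiv s$ and \emph{low} otherwise. High sites show $\Hh$, and low sites show $\V$, with probability $1/(1+a^2)$. A high or low site that shows the other value is a \emph{defect}.

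The shuffle passes from order $k-1$ to order $k$ as follows. The \emph{cells} are the faces with $i+j\equiv k+1$ and $|i|+|j|\le k-1$. If a cell has two dimers, they are removed. If it has one, the dimer moves to the opposite side. If it has none, it receives two vertical or two horizontal dimers, according as the coin at $(i,j,k+1)$ is $\V$ or $\Hh$.

At every even order the result is the two-periodic Aztec diamond. This is a case of Propp's rule \cite{Pr}. In that rule an empty cell receives a pair with probability proportional to its weight. The weights of order $k-1$ are obtained by giving each edge the weight of the opposite edge of its cell, divided by the total weight of the two pairs. At order $2s$ the cells are the $a$- and $b$-faces, so the coins are fair, and up to a constant factor the rule exchanges the weights $a$ and $1$. At order $2s-1$ a high cell therefore has horizontal edges of weight $1$ and vertical edges of weight $a$, and a low cell has the reverse. This gives the biased coins. The rule now multiplies all weights by one constant, and we arrive at the weights of order $2s-2$.

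We call $s$ the \emph{time} of the configuration of order $2s$. The process just described is \emph{the diamond}. The same moves, applied in all faces with $i+j\equiv k+1$, act on perfect matchings of the whole lattice. We call this setting \emph{the plane}, and we regard the initial matching as having order $0$.

\subsection{Polynuclear growth and the KPZ fixed point}
Write $(x,s)\preceq(x',s')$ if $|x'-x|\le s'-s$, and use $\prec$ if in addition the points differ. Let $\Pi$ be a Poisson process on $\R^2$ of intensity $a^2/8$. For $p\preceq p'$ let $\ell(p;p')$ be the largest $m$ for which there are points $p\prec p_1\prec\dots\prec p_m\preceq p'$ with all $p_l\in\Pi$. Otherwise put $\ell(p;p')=-\infty$. For $f:2\Z\to\Z\cup\{-\infty\}$, the PNG process \cite{PS} started from $f$ is
\[
L^f(x,s)=\max_{y\in2\Z}\big(f(y)+\ell(y,0;x,s)\big).
\]
Dauvergne and Vir\'ag \cite[Theorem 1.7]{DV} proved that
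\begin{equation}\label{eq:DV}
\ell_n(x,\sigma;y,\tau):=\frac{2\ell(xq_n,\sigma n/2;\,yq_n,\tau n/2)-a(\tau-\sigma)n/2}{p_n}\longrightarrow\cL(x,\sigma;y,\tau)
\end{equation}
in law, uniformly on compact subsets of $\{\sigma<\tau\}$. The continuous limit $\cL$ is the directed landscape \cite{DOV}. To recover the usual normalisation, multiply all lengths by $a/4$. The intensity becomes $2$, and the scales of time, space and height become $N$, $N^{2/3}$ and $N^{1/3}$ with $N=an/8\to\infty$.

The \emph{KPZ fixed point} started from $\ff$ is the process $(y,\tau)\mapsto\sup_x(\ff(x)+\cL(x,0;y,\tau))$. For the narrow wedge it is $\cL(0,0;y,\tau)$, and $\cL(0,0;y,1)+y^2$ is the Airy process.

\subsection{Geometric definitions}
An \emph{$a$-site} $z=(i,j;s)$ is an $a$-face at time $s$, so that $i\equiv s$ and $j\equiv s+1$. We write $A(z)$ for its height and define its \emph{depth} by
\[
d(z)=\tfrac12(s+3-j)\in\Z .
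\]
The depth is measured southwards, in a frame that moves with the edge. The smooth region will have $A=-1$, and we call $z$ a \emph{hole} if $A(z)\le-5$.

The squares of side $2$ centred at the $a$-faces tile the plane. Let $\partial_s$ be the union of the sides shared by a hole and a non-hole at time $s$. The \emph{interface} $\cI_s$ is the union of the components of $\partial_s$ of diameter at least $\log n$. For $x\in\R$ we put
\[
\cI_s(x)=\{j\in[0,3s]:(x,j)\in\cI_s\}.
\]

In the diamond, $\partial_s$ reaches the boundary at four points, near $(\pm s,\pm s)$, and it decomposes into loops and two paths. The \emph{last path} of \cite{BCJ2,JM} is the path that starts near $(-s,s)$. The convention used where two curves touch plays no role below.

Also in the diamond, $A(z)\le4d(z)-5$ (Lemma \ref{lem:melt}), and equality describes the northern frozen region. We call $z$ \emph{melted} if the inequality is strict. The \emph{frozen boundary} $\Phi_s(x)$ is the largest ordinate of a melted $a$-face at time $s$ in the column nearest to $x$.

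\begin{definition}\label{def:profile}
Let $f:2\Z\to\Z$ satisfy $|f|\le an$ and $|f(i+2)-f(i)|\le1$. An initial matching in the plane \emph{has profile $f$} if, for $z=(i,j;0)$, we have $A(z)=-1$ when $d(z)>f(i)$ and $A(z)\le-5$ when $d(z)\le f(i)$. The profile of the diamond is the function $f$ with $f(0)=0$ and $f=-\infty$ elsewhere.
\end{definition}

The simplest example is a single step, with heights $-1$ and $-5$ on the $a$-faces and $-3$ on the $b$-faces. Any number of further steps may lie to the north of the first one.

\subsection{Main results}
Convergence of random functions of $(y,\tau)$ means convergence in law, uniformly on compact subsets of $\R\times(0,\infty)$. In the next two theorems $s=\lfloor\tau n/2\rfloor$.

\begin{theorem}\label{thm:aztec}
Let $0<\gamma<3/5$. In the diamond, let $J_s(x)$ be the ordinate of an arbitrarily chosen point of the last path with abscissa $x$ at time $s$. Then
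\[
\Big(\frac{(1-a)s-J_s(yq_n)}{p_n},\ \frac{\Phi_s(yq_n)-(1+a)s}{p_n}\Big)\longrightarrow\big(\cL(0,0;y,\tau),\ \cL'(0,0;y,\tau)\big),
\]
where $\cL$ and $\cL'$ are independent directed landscapes.
\end{theorem}

\begin{theorem}\label{thm:plane}
Let $0<\gamma<3/5$. In the plane, start from matchings with profiles $f_n$. Assume that the functions $\ff_n(x)=2f_n(xq_n)/p_n$, interpolated linearly, converge to $\ff$ uniformly on compact sets and satisfy $\ff_n(x)\le C(1+|x|)$. Let $J_s(x)$ be an arbitrarily chosen element of $\cI_s(x)$. Then
\[
\frac{(1-a)s-J_s(yq_n)}{p_n}\longrightarrow\sup_{x\in\R}\big(\ff(x)+\cL(x,0;y,\tau)\big).
\]
\end{theorem}

The existence of the points $J_s(x)$, with high probability, is part of both statements. Since the choice of these points is arbitrary, overhangs vanish in the limit. Theorem \ref{thm:aztec} shows that the multi-time laws of the last path converge to those computed in \cite{JR,Liu}. Theorem \ref{thm:plane} with $f_n=0$ shows that a straight edge has Airy$_1$ fluctuations.

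Both theorems follow from a comparison with PNG. Put
\[
E=(1+a^2n)\log^3n,\qquad \delta=E/a .
\]

\begin{theorem}\label{thm:comp}
Let $0<\gamma<2/3$ and $T>1$. Consider the diamond or the plane, with profile $f$. On an enlarged probability space there are two processes $L^-$ and $L^+$, each with the law of $L^f$, such that with high probability the following holds for all integers $s\in[n/T,Tn]$ and all $|x|\le s/2$.
\begin{enumerate}[(a)]
\item The set $\cI_s(x)$ is non-empty, and each $j\in\cI_s(x)$ satisfies
\[
L^-(x,s-\delta)-E\le\tfrac12(s-j)\le L^+(x,s+\delta)+E .
\]
\item In the diamond, the last path has points with abscissa $x$, and all their ordinates lie in $\cI_s(x)$.
\item In the diamond, there are two further copies $\tilde L^\pm$ of $L^f$, with $\tilde L^-$ independent of $L^-$, such that
\[
\tilde L^-(x,s-\delta)-E\le\tfrac12(\Phi_s(x)-s)\le\tilde L^+(x,s+\delta)+E .
\]
\end{enumerate}
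\end{theorem}

The proof is completed at the end of Section \ref{sec:lower}.

\begin{proof}[Proof of Theorems \ref{thm:aztec} and \ref{thm:plane}]
For $\gamma<3/5$ we have $a\delta=E=o(p_n)$. Also $\delta=o(n)$ and $q_n=o(n)$. Fix a compact set of $(y,\tau)$, take $T$ large, and let
\[
X_n^\pm(y,\tau)=p_n^{-1}\big(2L^\pm(yq_n,s\pm\delta)-as\big).
\]
Each of $X_n^\pm$ converges to the asserted limit, by \eqref{eq:DV} in the diamond and by Lemma \ref{lem:png} in the plane. By Theorem \ref{thm:comp}, with high probability the rescaled $J_s$ lies between $X_n^--o(1)$ and $X_n^++o(1)$. Any subsequential limit of $(X_n^-,X_n^+)$ therefore consists of two continuous processes that are ordered and have the same law. Such processes are equal. Hence the rescaled $J_s$ differs from $X_n^-$ by a quantity that tends to zero uniformly, in probability. In the same way the rescaled $\Phi_s$ is close to the process built from $\tilde L^-$, which is independent of $X_n^-$.
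\end{proof}

\begin{remark}
The rough-smooth curve of \cite{CJ} crosses the axis $i=0$ at $j=s(1-a)/\sqrt{1+a^2}$. This differs from the PNG centring $(1-a)s$ by a term of order $a^2n$, which is $o(p_n)$ exactly when $\gamma<3/5$. So $3/5$ is the natural threshold for the theorems as stated. We expect the same limits for larger $\gamma$ and for fixed $a$, with modified constants, but we do not prove this.
\end{remark}

\section{The recursion and local inequalities}\label{sec:local}

For a site $(i,j,t)$ let $h(i,j,t)$ be the height of the face $(i,j)$ at order $t-1$. This is also its height at order $t$, since a move changes only the heights of cells. Thus $A(i,j;s)=h(i,j,2s+1)$. In the diamond $h$ is defined for $|i|+|j|\le t$, and $h=|i|-|j|$ at the \emph{boundary} sites $|i|+|j|=t$. The other sites of the diamond are \emph{interior}. In the plane, the sites with $t\ge2$ are interior.

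The shuffle has been used as a monotone height process in \cite{Zh,CT2}. We need it in the following form.

\begin{lemma}\label{lem:rec}
At an interior site,
\begin{equation}\label{eq:rec}
\max_\pm h(i,j\pm1,t-1)-1\ \le\ h(i,j,t)\ \le\ \min_\pm h(i\pm1,j,t-1)+1 .
\end{equation}
The first inequality is an equality if the coin is $\V$, and the second is an equality if the coin is $\Hh$.
\end{lemma}

\begin{proof}
Let $h_0$ be the height of the cell before the move. A horizontal neighbour has height $h_0+1$, or $h_0-3$ across a dimer. A vertical neighbour has height $h_0-1$, or $h_0+3$ across a dimer. If the cell is empty, the two bounds are $h_0-2$ and $h_0+2$, and these are the heights produced by a vertical and a horizontal pair. If the cell has a horizontal dimer, both bounds equal $h_0+2$. If it has a vertical dimer, both equal $h_0-2$. By the height rule at the new order, these values correspond to moving a single dimer and to removing a pair.
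\end{proof}

An $a$-site $z=(i,j;s)$ is a \emph{nucleation} if, with $t=2s+1$, the three coins at
\begin{equation}\label{eq:triple}
(i,j,t),\qquad(i,j-1,t-1),\qquad(i,j-2,t-2)
\end{equation}
all show $\V$. The middle site is high, and we call it the high site \emph{below} $z$. Different $a$-sites have disjoint triples. Hence nucleations occur independently, with probability
\[
\rho=\frac{a^2}{4(1+a^2)} .
\]

\begin{lemma}\label{lem:local}
Let $z=(i,j;s)$, $t=2s+1$ and $\eps=\pm1$. The following statements hold when the sites passed in going from $z$ to the right hand side are interior.
\begin{enumerate}[(i)]
\item If the low site $(i+\eps,j,t-1)$ is not a defect, then $A(z)\le\max_\pm A(i+\eps,j\pm1;s-1)$.
\item If the high site $(i,j+\eps,t-1)$ is not a defect, then $A(z)\ge\min_\pm A(i\pm1,j+\eps;s-1)$.
\item If $z$ is not a nucleation and the high sites $(i\pm1,j-2,t-3)$ are not defects, then
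\[A(z)\ge\min_{e\in\{-2,0,2\}}A(i+e,j-2;s-2).\]
\item If $z$ is a nucleation and the low sites $(i,j-1,t-3)$, $(i,j-3,t-3)$ are not defects, then
\[
A(z)\le\max\Big\{A(i+1,j+1;s-1),\ \max_{e\in\{0,2,4\}}A(i,j-e;s-2)-4\Big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), use the relevant inequality of \eqref{eq:rec} at $(i,j,t)$, and then the equality at the low or high site.

For (iii), one of the sites \eqref{eq:triple} shows $\Hh$. Step south to the first such site, using the lower bound in \eqref{eq:rec}. Step horizontally there to a minimising neighbour, and continue south to one of the sites $(i\pm1,j-2,t-3)$. This site shows $\Hh$, so we can step horizontally again. The two south steps contribute $-2$ and the two horizontal steps contribute $+2$.

For (iv), the coins $\V$ at the first two sites of \eqref{eq:triple} give
\[
A(z)=\max\{h(i,j+1,t-1)-1,\ h(i,j,t-2)-2,\ h(i,j-2,t-2)-2\}.
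\]
The first term is at most $h(i+1,j+1,t-2)$ by \eqref{eq:rec}. So is the second, because diagonally adjacent faces differ in height by $2$. The third site of \eqref{eq:triple} and the two low sites show $\V$, so the third term equals $\max_eh(i,j-e,t-4)-4$.
\end{proof}

A step from $(i,j;s)$ to $(i\pm1,j-1;s-1)$ preserves the depth, and a step to $(i\pm1,j+1;s-1)$ lowers it by one. The sites in (iii) have depth $d(z)$. In (iv), the site at time $s-1$ has depth $d(z)-1$, and those at time $s-2$ have depths $d(z)-1$, $d(z)$ and $d(z)+1$.

\begin{lemma}\label{lem:melt}
In the diamond $A(z)\le4d(z)-5$. If $z=(i,j;s)$ is melted and $d(z)\le0$, then $(i,j-4;s-2)$ is melted. If moreover the coins satisfy the hypothesis of Lemma \ref{lem:local}(ii) with $\eps=-1$, or that of Lemma \ref{lem:local}(iii), then one of the sites on the corresponding right hand side is melted.
\end{lemma}

\begin{proof}
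Let $u=t-2j-h$, which equals $4d-5-A$ at $a$-sites. On the boundary $u=2(|j|-j)\ge0$, and the upper bound in \eqref{eq:rec} gives $u\ge0$ everywhere by induction. A site with $j\ge0$ and $u>0$ is interior. By Lemma \ref{lem:rec}, its southern neighbour $(i,j-1,t-1)$ has $u>0$, and if the coin is $\Hh$ then so does one of the horizontal neighbours. Four south steps give the second claim. The proofs of (ii) with $\eps=-1$ and of (iii) use only these two kinds of steps, which gives the last claim.
\end{proof}

\section{Avoiding the defects}\label{sec:avoid}

Fix $T>1$ and put
\[
D=49,\qquad R=54,\qquad\kappa=a\log n,\qquad g=\lceil\log^2n\rceil .
\]
Note that $\kappa n+g\,an=o(\delta)$ and $g+a^2n=o(E)$. All statements below are for large $n$. They concern $a$-sites with $|i|\le Tn$, $|j|\le4Tn$ and $0\le s\le Tn$, and the sites reached from these by stepping back in time. All such sites lie well inside the cube $Q=[-10Tn,10Tn]^3$.

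In the diamond we call an $a$-site \emph{inner} if $|i|+|j|\le2s-4R$. Then Lemma \ref{lem:local} can be applied during the next $D$ steps back in time. Since $h$ is Lipschitz,
\begin{equation}\label{eq:outer}
\big|A(i,j;s)-(|i|-|j|)\big|\le C\qquad\text{at sites of the diamond that are not inner.}
\end{equation}

\subsection{An event of high probability}
A \emph{run of length $r$} is a sequence of defects $(i_l,j_l,2s_l)\in Q$, $0\le l\le r$, with $\Delta_l=s_{l-1}-s_l\ge1$ and
\[
\big||i_l-i_{l-1}|-\Delta_l\big|\le20R,\qquad|j_l-j_{l-1}|\le\Delta_l+20R\qquad(1\le l\le r),
\]
or a sequence with the same properties after $i$ and $j$ are exchanged. Let $\cG$ be the event that the following hold.
\begin{enumerate}
\item[(G1)] Every cube of side $\log^2n$ in $Q$ contains at most five defects.
\item[(G2)] Every run has $r\le C_1(a(s_0-s_r)+\log n)$.
\item[(G3)] There is no defect with $|i|+|j|\le t\le t_0$.
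\end{enumerate}
The constant $t_0$ is fixed in the proof of Lemma \ref{lem:flat}.

\begin{lemma}\label{lem:good}
If $C_1$ is large enough, then $\cG$ holds with high probability.
\end{lemma}

\begin{proof}
Since $a\le n^{-1/3}$, (G1) fails with probability at most $Cn^3(a^2\log^6n)^6\to0$. Condition (G3) fails with probability $O(a^2)$. Given a defect of a run and the next gap $\Delta_l$, there are at most $C\Delta_l$ positions for the next defect. The expected number of runs of length $r$ with $s_0-s_r\le S$ is therefore at most
\[
Cn^3(Ca^2)^r\sum_{\Delta_1+\dots+\Delta_r\le S}\Delta_1\cdots\Delta_r=Cn^3(Ca^2)^r\binom{S+r}{2r}\le Cn^3\Big(\frac{C'aS}{r}\Big)^{2r}.
\]
Take $r=\lceil C_1(aS+\log n)\rceil$ and sum over $S\le Cn$.
\end{proof}

From now on we work on $\cG$.

\subsection{Strides}
For $z=(i,j;s)$ let $B_r(z)$ be the set of sites $(i',j',2s')$ with $|i'-i|\le r$, $|j'-j|\le r$ and $s-r\le s'\le s$. We call $s'$ the time of such a site. We say that $z$ is \emph{low-clear} if $B_5(z)$ contains no low defect, and \emph{high-clear} if it contains no high defect.

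A \emph{horizontal plan} from $z$ is a sequence of $D$ signs. It prescribes the horizontal direction of each of $D$ steps $(i,j;s)\to(i\pm1,j\pm1;s-1)$ and leaves the vertical directions free. The plan is \emph{safe} if the hypothesis on the coin in Lemma \ref{lem:local}(i) holds at every step, for every choice of the vertical directions. Vertical plans are defined in the same way using Lemma \ref{lem:local}(ii). We write $P(\eps,r)$ for the plan with $r$ signs $-\eps$ followed by $D-r$ signs $\eps$.

\begin{lemma}\label{lem:stride}
Let $z=(i,j;s)$ be low-clear and let $\eps=\pm1$.
\begin{enumerate}[(a)]
\item The horizontal plan $P(\eps,r)$ is safe for some $r\in\{0,\dots,5\}$. We can take $r=0$ if $B_R(z)$ contains no defect.
\item There is $m\in\{14,21,\dots,49\}$ such that no defect in $B_R(z)$ has time in $[s-m-5,s-m+1]$. Every site reached from $z$ in $m$ steps is then both low-clear and high-clear.
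\end{enumerate}
The same holds for vertical plans from a high-clear site.
\end{lemma}

\begin{proof}
By (G1), $B_R(z)$ contains at most five defects. The first five steps of any plan use low sites in $B_5(z)$. For $l\ge5$, step $l$ of $P(\eps,r)$ uses a low site of time $s-l+1$ in the column $i+\eps(l-2r)$. Hence each defect obstructs at most one of the six plans, which proves (a). The six time intervals in (b) are disjoint, so one of them is free of defects. If $z'$ is reached in $m$ steps, then $B_5(z')\subset B_R(z)$, and its times lie in that interval. The vertical case is identical.
\end{proof}

A \emph{stride} in direction $\eps$ consists of the first $m$ steps of the plan $P(\eps,r)$, with the least $r$ and $m$ given by the lemma. Its displacement in direction $\eps$ is $m-2r\in[4,D]$. It ends at a clear site, so strides can be concatenated.

By Lemma \ref{lem:local}(i), the vertical directions in a horizontal stride can be chosen so that $A$ never decreases. By Lemma \ref{lem:local}(ii), the horizontal directions in a vertical stride can be chosen so that $A$ never increases. We always make these choices. In the diamond this is possible as long as the strides start at inner sites; after that we choose the free directions arbitrarily.

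\begin{lemma}\label{lem:steer}
Let $z=(i,j;s)$ be low-clear, and let $i_0$ and $s_0\ge0$ satisfy
\[
|i-i_0|\le(1-\kappa)(s-s_0)-g/10 .
\]
Make horizontal strides, each directed towards the column $i_0$, until the time is at most $s_0+D$. The final site $(i',j';s')$ is low-clear and satisfies $s_0\le s'\le s_0+D$ and $|i'-i_0|\le D$. The same holds for vertical strides from a high-clear site towards a row.
\end{lemma}

\begin{proof}
Only the bound on $|i'-i_0|$ needs proof. A stride that starts within distance $D$ of the column $i_0$ also ends within that distance. So if the bound fails, all strides have the same direction and none of them reaches the column.

Call a stride slow if $r>0$. Select every $R$-th slow stride, and for each selected one choose a defect in the box $B_R$ of its starting site. The starting times of consecutive selected strides differ by at least $14R$. Between them, the horizontal displacement falls short of the elapsed time by at most $10R$. The chosen defects therefore form a run. By (G2) there are at most $C(a(s-s_0)+\log n)$ slow strides. The total displacement is then at least
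\[
s-s_0-D-10C\big(a(s-s_0)+\log n\big)>|i-i_0| ,
\]
which is a contradiction.
\end{proof}

\subsection{The height of the smooth region}

\begin{lemma}\label{lem:flat}
\begin{enumerate}[(a)]
\item In the plane, every low-clear site has $A\le-1$. In the diamond, this holds for low-clear sites with $|i|\le(1-\kappa)s-g/5$.
\item In the diamond, every high-clear site with $|j|\le(1-\kappa)s-g/5$ has $A\ge-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the plane, make horizontal strides until the time is at most $D$, and then follow a safe plan to time $0$. There $A\le-1$ everywhere.

In the diamond we first claim that, for $2s\le t_0$,
\begin{equation}\label{eq:early}
A(i,j;s)\le-1\ \text{ if }|i|\le s,\qquad A(i,j;s)\ge-1\ \text{ if }|j|\le s+1 .
\end{equation}
At boundary sites this follows from $A=|i|-|j|$ and $|i|+|j|=2s+1$. At interior sites we use induction on $s$. If $|i|\le s$, choose $i'=i\pm1$ with $|i'|\le s-1$. The low site $(i',j,2s)$ has height at most $-2$. This is immediate if it is a boundary site, and otherwise it follows from (G3) and the induction hypothesis. So $A\le-1$ by \eqref{eq:rec}. If $|j|\le s+1$, choose $j'=j\pm1$ with $|j'|\le s$. In the same way the high site $(i,j',2s)$ has height at least $0$, and so $A\ge-1$.

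Now let $s_0>D$ be a large constant and set $t_0=2(s_0+D)$. For (a), apply Lemma \ref{lem:steer} with $i_0=0$. The route ends within distance $D$ of the column $0$ at a time at least $s_0$, and it moves one column per step. So all its sites satisfy $|i|\le s-(s_0-D)$. Suppose that some stride starts at a site that is not inner, and take the first such site. By \eqref{eq:outer} it has $A\le-5$ if $s_0$ is large enough. If there is no such site, \eqref{eq:early} applies at the final site. In both cases $A$ has not decreased along the route, and (a) follows. Part (b) is proved in the same way, with vertical strides towards the row $0$.
\end{proof}

\section{The upper bounds}\label{sec:upper}

An $a$-site $z$ is \emph{crowded} if $B_R(z)$ contains at least two high defects. Fix a sign $\sigma$, and call $\sigma d(z)$ the \emph{level} of $z$. We use $\sigma=1$ for the interface and $\sigma=-1$ for the frozen boundary.

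\begin{definition}
A \emph{ladder} is a sequence of $a$-sites $z_l=(i_l,j_l;s_l)$, $0\le l\le m$, with $s_0\ge0$ and $(i_{l-1},s_{l-1})\prec(i_l,s_l)$, that has the following two properties.
\begin{enumerate}[(1)]
\item The level of $z_0$ is at most $f(y)+2g$ for some $y$ with $|i_0-y|\le s_0+2g$.
\item For each $l\ge1$, one of three things happens from $z_{l-1}$ to $z_l$: the level does not increase; it increases by one and $z_l$ is a nucleation; or it increases by at most five and $z_l$ is crowded.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:ladder}
On an enlarged probability space there is a copy $L$ of $L^f$ such that, with high probability, every ladder ending at a site $(i,j;s)$ with $|i|,s\le Tn$ ends at a level at most $L(i,s+\delta/2)+E/2$.
\end{lemma}

\begin{proof}
\emph{Step 1: a barrier.} We define $F(i,s)$ for $i\equiv s$ and $s\ge-2g$. Let $F(i,-2g)=f(i)+2g$, and for $s>-2g$ let
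\[
M(i,s)=\max_\pm F(i\pm1,s-1),\qquad F(i,s)=M(i,s)+\omega(i,s)+5\beta(i,s).
\]
Here $\omega(i,s)$ is the indicator that the $a$-site with column $i$, time $s$ and level $M(i,s)+1$ is a nucleation. Similarly $\beta(i,s)$ is the indicator that one of the $a$-sites with column $i$, time $s$ and level in $(M(i,s),M(i,s)+5]$ is crowded. If $M=-\infty$, use $0$ in place of $M$ in defining $\omega$ and $\beta$.

Every site $z_l$ of a ladder has level at most $F(i_l,s_l)$. For $l=0$ this holds because $F$ is increasing for $\preceq$. For $l\ge1$, by induction $M(i_l,s_l)$ is at least the level of $z_{l-1}$. If the level of $z_l$ exceeds $M(i_l,s_l)$, then either the excess is one and $\omega(i_l,s_l)=1$, or the excess is at most five and $\beta(i_l,s_l)=1$.

Let $G$ solve the same recursion as $F$, with the same $\omega$ and initial values but without $\beta$. Let $G_\beta$ be the largest sum of $\beta$ along a $\prec$-chain that ends in $\{|i|,s\le Tn\}$. Then $F\le G+5G_\beta$ in this region.

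\emph{Step 2: the laws of $\omega$ and $\beta$.} Let $\cF_s$ be generated by the coins \eqref{eq:triple} of all $a$-sites of time at most $s$. Then $F(\cdot,s)$ and $\beta(\cdot,s)$ are $\cF_s$-measurable, and $M(\cdot,s)$ is $\cF_{s-1}$-measurable. So the $\omega(i,s)$ are independent Bernoulli variables with mean $\rho$.

The barrier increases by at most $6$ in a step. Hence $\cF_{s-R-1}$ determines $M(i,s)$ up to $6R+1$ possible values. Whether a site of time $s$ is crowded is independent of $\cF_{s-R-1}$. It follows that
\[
\P(\beta(i,s)=1\mid\cF_{s-R-1})\le Ca^4 .
\]
By Lemma \ref{lem:count}, with high probability $G_\beta\le C(a^2n+\log n)$, and $G\le Can$ in the region considered.

\emph{Step 3: passing to Poisson points.} By Lemma \ref{lem:layers}, on an enlarged space $G$ is the layered passage time of independent Bernoulli fields, one for each level $l$. Attach to each lattice point $(i,s)$ the square $\{(x,s'):|x-i|+|s'-s|<1\}$, which has area $2$. Since $\rho\le1-e^{-a^2/4}$, there are independent Poisson processes $\Xi_l$ of intensity $a^2/8$ such that the square of every occupied lattice point of level $l$ contains a point of $\Xi_l$.

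Translate $\Xi_l$ forward in time by $2g+2(l+an)$. The translated processes are again independent Poisson processes. Let $L+2g$ be their layered passage time started from $f+2g$ at time $0$. By Lemma \ref{lem:layers}, $L$ is a copy of $L^f$.

Take a lattice chain that starts from $(y,-2g)$ and realises $G(i,s)=k$. Its levels are at least $1-an$. Replace each of its points by a Poisson point in the same square. This changes the quantity $\Delta s-|\Delta x|$ between consecutive points by less than $2$, while the translation increases it by $2$. We obtain a chain from $(y,0)$ to $(i,s+2g+2(k+an)+1)$. Since $k\le Can$, it follows that $G(i,s)\le L(i,s+\delta/2)+2g$. Finally, $2g+5G_\beta\le E/2$.
\end{proof}

Let $L^+$ and $\tilde L^+$ be the processes given by Lemma \ref{lem:ladder} for $\sigma=1$ and $\sigma=-1$.

\begin{proposition}\label{prop:upper}
With high probability the following holds for all $z=(i,j;s)$.
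\begin{enumerate}[(a)]
\item If $z$ is a high-clear hole, with $j\ge0$ in the case of the diamond, then
\[d(z)\le L^+(i,s+\delta/2)+E/2.\]
\item In the diamond, if $z$ is melted and $d(z)\le0$, then $-d(z)\le\tilde L^+(i,s+\delta/2)+E/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we construct, backwards in time, a ladder that ends at $z$.

(a) Let $w$ be a high-clear hole of time greater than $D$, and in the diamond assume that it is inner. If $w$ is crowded, make one vertical stride to the south. It ends at a high-clear hole. It contains at most five north steps, so the depth has dropped by at most five.

If $w$ is not crowded, take $m$ from Lemma \ref{lem:stride}(b) and go back $m$ units of time by the following rule.
\begin{itemize}
\item If the high site below the current site is not a defect, use Lemma \ref{lem:local}(ii) with $\eps=-1$.
\item If the current site is a nucleation, use Lemma \ref{lem:local}(ii) with $\eps=1$.
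\item Otherwise use Lemma \ref{lem:local}(iii).
\end{itemize}
In the last two cases the high site below the current site is the only high defect in $B_R(w)$, so the hypotheses of the lemma hold. By the choice of $m$, the double step in the third case does not overshoot. Each move leads to a hole, the depth drops only on leaving a nucleation, and the final site is high-clear. So in both the crowded and the uncrowded case the moves, read forwards in time, have property (2) of a ladder.

Starting from $z$, we repeat these moves. It remains to stop at a site with property (1).

In the plane, stop when the time is at most $D$. From there a safe vertical plan to the south leads to a hole $(y,\cdot\,;0)$ whose depth is smaller by at most five. The stopping site therefore has depth at most $f(y)+5$.

In the diamond, stop when the time is at most $g/2$ or the site is not inner. By Lemma \ref{lem:flat}(b), a high-clear hole of time greater than $g/2$ has $|j|>g/4$. So $j$ stays non-negative along the construction. If the stopping site has $s\le g/2$, then $d\le2g$ and $|i|\le2s+1\le s+2g$. If it is not inner, then $|i|+j\ge2s-C$, and $|i|-j\le C$ by \eqref{eq:outer}. Hence $j\ge s-C$, which gives $d\le C'$ and $|i|\le s+C'$. In both cases (1) holds with $y=0$.

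(b) We use Lemma \ref{lem:melt}. From a melted site $(i,j;s)$ with $d\le0$ that is crowded or is a nucleation, move to $(i,j-4;s-2)$. This site is melted and its depth is larger by one. From any other melted site with $d\le0$, the first or third rule above leads to a melted site of the same depth. The time decreases at each move, so eventually we reach a site of the diamond of depth $1$. It has $j=s+1$, and hence $|i|\le s$. Read forwards, this is a ladder for $\sigma=-1$.
\end{proof}

\section{The lower bounds}\label{sec:lower}

A nucleation $(i,j;s)$ is \emph{good} if there is no low defect $(i',j',2s')$ with $|i'-i|,|j'-j|,|s'-s|\le3R$. For $r>0$ write
\[
(i,s)\ll_r(i',s')\qquad\text{if}\qquad|i'-i|\le(1-\kappa)(s'-s)-r .
\]
This relation is transitive. We apply it to $a$-sites by ignoring their ordinates. Put $f^-=f-D$ in the plane and $f^-=f$ in the diamond.

\begin{lemma}\label{lem:chain}
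\begin{enumerate}[(a)]
\item Let $k_0=f^-(y)$ be finite, let $k\ge k_0$, and put $z_{k_0}=(y,0)$. Suppose that $z_{k_0}\ll_gz_{k_0+1}\ll_g\dots\ll_gz_k$, where $z_l$ is a good nucleation of depth $l$ for $l>k_0$. Then every low-clear site $z$ with $d(z)\le k$ and $z_k\ll_{g/2}z$ is a hole.
\item In the diamond, suppose that $(0,0)\ll_gz_0\ll_g\dots\ll_gz_k$, where $z_l$ is a good nucleation of depth $1-l$. Then every low-clear site $z$ with $d(z)=1-k$ and $z_k\ll_{g/2}z$ is melted.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use induction on $k$, starting with $k=k_0$. In the diamond $k_0=0$, and every site with $d\le0$ is a hole by Lemma \ref{lem:melt}. In the plane, apply Lemma \ref{lem:steer} with $(i_0,s_0)=(y,0)$, and then follow a safe plan to time $0$. The depth never increases, so we reach a site within $2D$ columns of $y$ whose depth is at most $f(y)-D$. This site is a hole by Definition \ref{def:profile}. Since $A$ does not decrease along the route, $z$ is a hole.

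Now let $k>k_0$ and write $z_k=(i_k,j_k;s_k)$. Call a site \emph{near} if its column and time differ from $i_k$ and $s_k$ by at most $2D$. Every near site $w$ satisfies $z_{k-1}\ll_{g/2}w$. Because $z_k$ is good, near sites of depth $k-1$, $k$ or $k+1$ are low-clear. In the diamond they are also inner, since $k\ge1$ and $|i_k|\le(1-\kappa)s_k-gk$.

First, $z_k$ is a hole. Indeed, in Lemma \ref{lem:local}(iv) the site at time $s_k-1$ is a hole by the induction hypothesis, and the sites at time $s_k-2$ have $A\le-1$ by Lemma \ref{lem:flat}(a).

Next, apply Lemma \ref{lem:steer} to $z$ with $(i_0,s_0)=(i_k,s_k+D)$. In the diamond all sites of the route satisfy $|i|\le s-g$. If one of the strides starts at a site that is not inner, the first such site is a hole by \eqref{eq:outer}, and we are done. Otherwise we reach a near, low-clear site $z'=(i',j';s')$ with
\[
A(z)\le A(z'),\qquad d(z')\le k,\qquad|i'-i_k|\le D\le s'-s_k .
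\]
If $d(z')<k$, then $z'$ is a hole by the induction hypothesis. If $d(z')=k$, apply Lemma \ref{lem:local}(i) along a lattice path from $(i',s')$ to $(i_k,s_k)$. No low defect is met, since $z_k$ is good. We arrive either at $z_k$ or at a near site of depth $k-1$, and both are holes. So $z$ is a hole.

(b) Put $e=1-k$. A site of depth $e$ is melted exactly when $A\le4e-9$. By Lemma \ref{lem:melt}, this inequality holds automatically at depths less than $e$. Since $|i_k|\le(1-\kappa)s_k-g(k+1)$, the sites of depth $e$ used below are inner.

We again use induction on $k$, and apply Lemma \ref{lem:local}(iv) at $z_k$. The site at time $s_k-1$ has $A\le4e-9$. The sites at time $s_k-2$ of depths $e-1$ and $e$ have $A\le4e-5$. So does the one of depth $e+1$: for $k\ge1$ it is melted by the induction hypothesis, and for $k=0$ this is Lemma \ref{lem:flat}(a). Hence $A(z_k)\le4e-9$. Now follow the route of part (a) from $z$ towards $z_k$, and stop if the depth drops below $e$. Wherever the route stops, we get $A(z)\le4e-9$.
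\end{proof}

\begin{lemma}\label{lem:dom}
The good nucleations in $Q$ stochastically dominate an independent Bernoulli field of density $\rho(1-Ca^2)$.
\end{lemma}

\begin{proof}
The indicator that $z$ is a good nucleation is $X_z=\nu_zY_z$. Here $\nu_z$ indicates a nucleation and $Y_z$ indicates the absence of nearby low defects. The $\nu_z$ are independent of each other and of the low coins. Fix $z$ and condition on $X_w$ for all other $w$ in $Q$. The conditional law of the low coins has a density, with respect to their original law, proportional to
\[
\prod_{w:X_w=1}Y_w\prod_{w:X_w=0}(1-\rho Y_w).
\]
Adding one low defect multiplies this by at most $(1-\rho)^{-C}\le2$. So each low site is a defect with conditional probability at most $2a^2$. Hence $X_z=1$ with conditional probability at least $\rho(1-Ca^2)$. Revealing the $X_z$ one at a time gives the domination.
\end{proof}

\begin{proposition}\label{prop:lower}
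On an enlarged probability space there is a copy $L^-$ of $L^f$, and in the diamond a second independent copy $\tilde L^-$, such that with high probability the following holds for all low-clear $z=(i,j;s)$.
\begin{enumerate}[(a)]
\item If $d(z)\le L^-(i,s-\delta/2)-D$, then $z$ is a hole.
\item In the diamond, if $-d(z)\le\tilde L^-(i,s-\delta/2)-1$, then $z$ is melted.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $(1-\kappa)a^2/4\le\rho(1-Ca^2)$. By Lemma \ref{lem:dom} there are independent Poisson processes $\Xi_l$, $l\in\Z$, of intensity $(1-\kappa)a^2/8$ with the following property. If the square of $(i,s)$ used in Lemma \ref{lem:ladder} contains a point of $\Xi_l$, then the $a$-site with column $i$, time $s$ and depth $l$ is a good nucleation, provided it lies in $Q$.

(a) Apply to $\Xi_l$ the map
\[
(x,s)\longmapsto\big(x,\ (1-\kappa)s-2g(l+2an)\big).
\]
The images are independent Poisson processes of intensity $a^2/8$. Let $\hat L$ be their layered passage time started from $f^-$. Put $L^-=\hat L+D$ in the plane and $L^-=\hat L$ in the diamond. By Lemma \ref{lem:layers} this is a copy of $L^f$. By Lemma \ref{lem:count}, with high probability $\hat L\le Can$ in the region considered.

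Take a chain that starts from $(y,0)$ and realises $\hat L(i,s-\delta/2)=k$. Undo the map and replace each point by the centre of its square. We obtain good nucleations $z_l$ of depth $l$, for $f^-(y)<l\le k$. Rounding changes $(1-\kappa)\Delta s-|\Delta x|$ by at most $2$, so $(y,0)\ll_gz_{f^-(y)+1}\ll_g\dots\ll_gz_k$. The last point satisfies
\[
|i-i_k|\le(1-\kappa)(s-s_k)+\kappa s+2g(k+2an)+1-\delta/2 .
\]
Since $\kappa n+g\,an=o(\delta)$, this gives $z_k\ll_gz$. The same is true, with $z_k=(y,0)$, when the chain is empty. Now Lemma \ref{lem:chain}(a) applies.

(b) In the diamond, $L^-$ depends only on the $\Xi_l$ with $l\ge1$. For $l\ge1$ apply to $\Xi_{1-l}$ the map
\[
(x,s)\longmapsto\big(x,\ (1-\kappa)(s-\delta/8)-2gl\big).
\]
Let $\tilde L^-$ be the layered passage time of the images, started from $f$. It is a copy of $L^f$ that is independent of $L^-$.

Since $a\delta\to\infty$, with high probability $\Xi_1$ provides a good nucleation $z_0$ of depth $1$ with $(0,0)\ll_gz_0\ll_g(0,\delta/8)$. Suppose that $\tilde L^-(i,s-\delta/2)=k\ge0$. As in (a), we get good nucleations $z_l$ of depth $1-l$ with $z_0\ll_gz_1\ll_g\dots\ll_gz_k\ll_gz$. If $1-k\le d(z)\le1$, apply Lemma \ref{lem:chain}(b) to an initial part of this chain. If $d(z)\ge2$, then $A(z)\le-1<4d(z)-5$ by Lemma \ref{lem:flat}(a).
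\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Call an $a$-site clear if it is both low-clear and high-clear. Let $(x,j)\in\cI_s$. Its component has diameter at least $\log n$. By (G1), the sites within distance $\log n$ that are not clear are covered by five squares of bounded size. So within bounded distance of $(x,j)$ there are a clear hole and a clear non-hole.

In the diamond, Lemma \ref{lem:flat}(b) now shows that $\cI_s$ does not meet the band $|j|\le s/2$. The last path joins two of the four points near $(\pm s,\pm s)$, so it is contained in $\cI_s$. It cannot cross the band, so it ends near $(s,s)$ and meets every vertical line with $|x|\le s/2$. This proves (b).

For $j\in\cI_s(x)$, apply Proposition \ref{prop:upper}(a) to the clear hole and Proposition \ref{prop:lower}(a) to the clear non-hole. The processes $L^\pm$ are increasing for $\preceq$, so the bounded displacements are absorbed when $\delta/2$ and $E/2$ are replaced by $\delta$ and $E$. This gives the bounds in (a).

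We next show that $\cI_s(x)$ is non-empty in the plane. By (G1) and the two propositions, the column nearest to $x$ contains $\lceil\log n\rceil$ consecutive holes, and also $\lceil\log n\rceil$ consecutive non-holes, all with depths $O(an)$. Let $S$ be the component of the union of the closed squares of holes that contains the first stretch. Let $S'$ be the component of $\R^2\setminus S$ that contains the second. The boundary of $S'$ is connected, because the plane is unicoherent, and it is contained in $\partial_s$. It separates the two stretches. So it has diameter at least $\log n$, and it meets the vertical line through $x$ between them.

Finally, the upper bound in (c) follows from Proposition \ref{prop:upper}(b). The lower bound follows from Proposition \ref{prop:lower}(b), since by (G1) any $C$ consecutive $a$-faces of a column include a clear one.
\end{proof}

\section{Lemmas on last passage percolation}\label{sec:misc}

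The lemmas of this section do not involve the dimer model.

\begin{lemma}\label{lem:count}
Let $\zeta$ be a random $\{0,1\}$-valued field on $\{(i,s):i\equiv s\}$, and let $\theta=\theta_n\to0$. Assume that, for any $r$ points whose times differ pairwise by more than $R$, the probability that $\zeta=1$ at all of them is at most $\theta^{2r}$. Then with high probability the sum of $\zeta$ along every $\prec$-chain in $[-Cn,Cn]^2$ is at most $C'(\theta n+\log n)$. The same bound holds for chains in a Poisson process of intensity $\theta^2$.
\end{lemma}

\begin{proof}
A chain with sum at least $(R+1)r$ contains $r$ occupied points whose times differ by more than $R$. In the coordinates $s\pm i$ a chain is a pair of weakly increasing sequences. So for $r\le n$ there are at most $(C''n/r)^{2r}$ chains of $r$ points. Take $r$ to be a large multiple of $\theta n+\log n$ and use the union bound. In the Poisson case the expected number of chains of $r$ points is at most $(C''\theta n)^{2r}/(r!)^2$.
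\end{proof}

Let $\Xi_l$, $l\in\Z$, be independent copies of $\Pi$, and let $f$ be bounded above. The \emph{layered passage time} $\hat L^f(p)$ is the largest $k$ for which there are $y$ with $-\infty<f(y)\le k$ and a chain
\[
(y,0)\prec p_{f(y)+1}\prec\dots\prec p_k\preceq p,\qquad p_l\in\Xi_l .
\]
When $k=f(y)$ the condition is just $(y,0)\preceq p$. The next lemma is a form of the Markov property of Hammersley's lines; compare \cite{BG}.

\begin{lemma}\label{lem:layers}
The processes $\hat L^f$ and $L^f$ have the same law. This remains true when $\Pi$ is replaced by an independent Bernoulli field on $\{(i,s):i\equiv s\}$.
\end{lemma}

\begin{proof}
For $p$ at a positive time let $M(p)=\sup_{p'\prec p}\hat L^f(p')$. Let $\Pi'$ be the set of $p$ such that $p\in\Xi_{M(p)+1}$, using $\Xi_1$ where $M=-\infty$. Then $\hat L^f(p)=M(p)+\mathbf 1\{p\in\Pi'\}$. This is the recursion that determines $L^f$ from the points $\Pi'$. The value $M(p)$ depends only on points at strictly earlier times. On the lattice, $\Pi'$ is therefore an independent Bernoulli field of the same density. In the continuum, the compensator of $\Pi'$ is $a^2/8$ times Lebesgue measure, and a simple point process with this deterministic compensator is Poisson.
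\end{proof}

\begin{lemma}\label{lem:png}
Under the assumptions of Theorem \ref{thm:plane}, the process $\max_{x\in2\Z/q_n}(\ff_n(x)+\ell_n(x,0;y,\tau))$ converges to $\sup_x(\ff(x)+\cL(x,0;y,\tau))$.
\end{lemma}

\begin{proof}
Fix a compact set $K\subset\R\times(0,T]$. By \eqref{eq:DV} it suffices to show that large $|x|$ do not contribute, uniformly in $n$. Let $M$ be large, and let $\mathcal A$ be the event that $\ell_n(y,\tau;0,T+1)\ge-M$ on $K$. By \eqref{eq:DV} its probability is close to one. For $k\in\Z$ let $\mathcal B_k$ be the event that $\mathcal A$ holds and that $\ell_n(x,0;y,\tau)\ge-k^2/(4T+8)$ for some $x\in[k,k+1]\cap2\Z/q_n$ and some $(y,\tau)\in K$.

On $\mathcal B_k$, choose such an $x$ as a function of the points of $\Pi$ at positive times. Conditionally on these points, $\ell_n(k,-1;x,0)\ge-M$ with probability at least $1/2$. Concatenating chains, we get for large $|k|$
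\[
\P(\mathcal B_k)\le2\,\P\big(\ell_n(k,-1;0,T+1)\ge-k^2/(2T+4)\big).
\]

Let $\ell_\theta$ be the length of the longest chain in a rectangle that contains $\theta^2$ Poisson points on average. By \cite{Se} and superadditivity, for $x\ge2$,
\[
\P(\ell_\theta\ge x\theta)\le e^{-\theta I(x)},\qquad I(x)=2x\cosh^{-1}(x/2)-2\sqrt{x^2-4}.
\]
In particular $\P(\ell_\theta\ge2\theta+r)\le\exp(-c\min(r^{3/2}\theta^{-1/2},r))$. If the two endpoints above are ordered, their rectangle has $2\theta\le2(T+2)N-k^2N^{1/3}/(T+2)$, where $N=an/8$. Hence $\P(\mathcal B_k)\le2e^{-ck^2}$ uniformly in $n$.

This bound is summable in $k$. Since $\ff_n(x)\le C(1+|x|)$ and the term $x=0$ is tight on $K$, the maximisers are tight. The same estimates pass to the limit $\cL$, and the lemma follows.
\end{proof}

\end{document}
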